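\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{exa}[lem]{Example}
\newtheorem{defi}[lem]{Definition}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\nil}{\mathfrak{n}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ord}{\operatorname{ord}}

\title{Quantum Cohomology And The Localized Grothendieck Ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $K_{0}$ be the Grothendieck ring of complex varieties, $\LL$ the class of
the affine line, and $\mathcal{M}=K_{0}[\LL^{-1}]$. Larsen and Lunts \cite{LL}
showed that smooth projective varieties with the same class in $K_{0}$ are
stably birational. This class therefore determines whether a variety is
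uniruled and, if it is not, its birational type \cite{LS}. Their argument works
modulo $\LL$ and gives no information in $\mathcal{M}$. In fact Borisov
\cite{Bo} found Calabi-Yau threefolds which have the same class in
$\mathcal{M}$ and are not birational. Following Kuznetsov and Shinder \cite{KS},
we call two smooth projective varieties {\it L-equivalent} if their classes in
$\mathcal{M}$ agree. In this paper we ask how much of the birational
classification is preserved by L-equivalence.

L-equivalent varieties have the same dimension and the same Hodge numbers.
Efimov \cite{E} obtained finer invariants from integral Hodge structures.
Invariants of this kind do not always separate the two ends of the
classification, since a variety of general type can have the same integral Hodge
structures as a rational variety. We will separate them by using quantum
cohomology.

All varieties in this paper are irreducible. A {\it smooth minimal model} of $X$
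is a smooth projective variety which is birational to $X$ and has nef canonical
class. Our first result is the following

\begin{thm} \label{thm:uniruled}
Let $X$ be a smooth projective variety of dimension $n\geq 1$ which has a smooth
minimal model. Then $[X]$ does not lie in the $\ZZ[\LL,\LL^{-1}]$-submodule of
$\mathcal{M}$ generated by the varieties of dimension less than $n$ and the
uniruled varieties of dimension $n$. In particular, $X$ is not L-equivalent to a
uniruled variety.
\end{thm}

If $X$ has a smooth minimal model $X_{0}$, its {\it numerical dimension}
$\nu(X)$ is the largest $k$ with $c_{1}(X_{0})^{k}\neq 0$ in rational
cohomology. It equals the Kodaira dimension whenever $K_{X_{0}}$ is semiample.

\begin{thm} \label{thm:kodaira}
Let $X$ and $Y$ be L-equivalent smooth projective varieties.

{\rm (i)} If both have smooth minimal models, then $\nu(X)=\nu(Y)$.

{\rm (ii)} If $K_{X}$ is nef, then for every $k$ the cup products with
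$c_{1}(X)^{k}$ and with $c_{1}(Y)^{k}$ have the same rank on even cohomology. In
particular, if $K_{X}$ is numerically trivial, so is $K_{Y}$.
\end{thm}

A surface which is not uniruled has a smooth minimal model with semiample
canonical class. So these two theorems give

\begin{cor}
L-equivalent smooth projective surfaces have the same Kodaira dimension.
\end{cor}

The link with quantum cohomology comes from the decomposition theorems of
Iritani \cite{I} and of Iritani and Koto \cite{IK}. Katzarkov, Kontsevich,
Pantev and Yu \cite{KKPY} observed that, by these theorems, the generalized
eigenspaces of the Euler vector field behave additively under blow-ups, and that
there is only one such space when the canonical class is nef. We use this idea
in Section~\ref{sec:additive}. To apply it, we need a property of the quantum
cohomology of a minimal $n$-fold which no uniruled $n$-fold and no variety of
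smaller dimension can have. Let $QH(X)$ be the even big quantum cohomology
algebra of $X$ at the generic point (see Section~\ref{sec:generic}), and let
$\nil(X)$ be its nilradical.

\begin{defi}
The {\bf depth} of $X$ is the largest integer $k\geq 0$ such that
$\nil(X)^{k}\neq 0$.
\end{defi}

Most of the paper is devoted to the proof of the following

\begin{thm} \label{thm:depth}
A smooth projective variety of dimension $n$ has depth at most $n$. If it is
uniruled, its depth is at most $n-1$.
\end{thm}

For the cup product the first statement is obvious. For the quantum product it
is not, because curves with positive first Chern number lower the degree. The
closest earlier results that we know concern the small quantum connection of
monotone manifolds. Pomerleano and Seidel \cite{PS} bounded the Jordan blocks of
its monodromy in the presence of a smooth anticanonical divisor. Chen \cite{Ch}
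proved that it has unramified exponential type, by comparing its $p$-curvature
with quantum Steenrod operations. Both works build on Katz's use of
$p$-curvature \cite{Ka}, and so do we. Gromov-Witten invariants of a general
projective variety have denominators, so we work with Givental's
permutation-equivariant quantum K-theory \cite{G}, which is defined over $\ZZ$.
The role of the $p$-curvature is played by the $p$-th power of a $q$-difference
operator at a $p$-th root of unity. For quasimaps, such operators were studied
by Koroteev and Smirnov \cite{KoS} and by Bai and Lee \cite{BL}.

We prove the two halves of Theorem~\ref{thm:depth} in Sections~\ref{sec:bound}
and \ref{sec:necessary}. Theorems~\ref{thm:uniruled} and \ref{thm:kodaira} are
proved in Section~\ref{sec:sufficient}. We do not prove that L-equivalence
preserves uniruledness for all varieties, because in dimension at least $3$ a
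variety may have only singular minimal models. Our argument would give this if
every variety which is not uniruled had depth equal to its dimension. We do not
know whether that is true.

\section{Preliminaries}

This section fixes the notation and states the results on quantum cohomology and
quantum K-theory which we need. Until the end of Section~\ref{sec:necessary},
$X$ is a fixed smooth projective variety of dimension $n\geq 1$.

\subsection{Quantum cohomology}

Let $H=H^{\rm even}(X,\CC)$, with Poincar\'e pairing $(\,,\,)$ and homogeneous
basis $\gamma_{1}=1,\ldots,\gamma_{N}$. A class $a\in H^{2j}$ has
$\deg a=j$. Curve classes $\beta$ are taken modulo torsion. For
$\tau=\sum\tau^{i}\gamma_{i}$, the quantum product is defined by
\[ (a\bullet b,c)=\sum_{\beta,k}\frac{Q^{\beta}}{k!}
   \langle a,b,c,\tau,\ldots,\tau\rangle_{0,k+3,\beta}. \]
The Euler vector field is
$E=c_{1}(X)+\sum(1-\deg\gamma_{i})\tau^{i}\gamma_{i}$. Let $\mu$ act on $H^{2j}$
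by $j-n/2$, and put
\[ \nabla=z\partial_{z}+\mu-z^{-1}E\bullet. \]
The fundamental solution $M(\tau,z)=1+O(z^{-1})$ is given by
\begin{equation} \label{eqn:M}
 (Ma,b)=(a,b)+\sum_{(\beta,k)\neq(0,0)}\frac{Q^{\beta}}{k!}
 \Big\langle a,\tau,\ldots,\tau,\frac{b}{z-\psi}\Big\rangle_{0,k+2,\beta}.
\end{equation}
For $D\in H^{2}$ let $\partial_{D}Q^{\beta}=(D\cdot\beta)Q^{\beta}$. We have the
standard equations
\begin{equation} \label{eqn:QDE}
 z\frac{\partial M}{\partial\tau^{i}}=M\circ(\gamma_{i}\bullet),\qquad
 (z\partial_{D}+D)M=M\circ(D\bullet),
\end{equation}
\begin{equation} \label{eqn:hom}
 (z\partial_{z}+\mu-z^{-1}c_{1}(X))\circ M=M\circ\nabla .
\end{equation}
A class written without $\bullet$ acts by the cup product.

We also use the theorem of Koll\'ar \cite{Ko} and Ruan \cite{R}. If $X$ is
uniruled, then $\langle[{\rm pt}],a_{1},\ldots,a_{k}\rangle_{0,k+1,\beta}\neq0$
for some $\beta\neq0$ and some $a_{i}\in H$.

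\subsection{The generic point} \label{sec:generic}

Write $\tau=\tau_{2}+\tau'$, where $\tau_{2}$ is the component in $H^{2}$. By the
divisor and dimension axioms, each structure constant of $\bullet$ has the form
\begin{equation} \label{eqn:series}
 \sum_{\beta}c_{\beta}(\tau')\,Q^{\beta}e^{\tau_{2}\cdot\beta}
\end{equation}
with polynomials $c_{\beta}$. These series and the coordinates of $\tau'$
generate a $\CC$-algebra $R_{X}$, which is a domain. Let $F_{X}$ be an algebraic
closure of its fraction field. We define $QH(X)=(H\otimes F_{X},\bullet)$. In
characteristic zero, nilradicals commute with field extensions. So the depth can
be computed after any embedding of $R_{X}$ into a field. The next lemma supplies
such embeddings.

\begin{lem} \label{lem:generic}
Consider a substitution $\tau=\tau^{\circ}+y$, where the coordinates of $y$ are
independent formal variables and $\tau^{\circ}$ is a power series in some
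Novikov variables over a field containing $\CC$. Suppose that each $Q^{\beta}$
is replaced by a nonzero multiple of a monomial of degree $\omega\cdot\beta$ in
these variables, where $\omega$ is ample. If this substitution is defined, it is
injective on $R_{X}$.
\end{lem}
{\bf Proof}: Every element of $R_{X}$ has the form (\ref{eqn:series}). Take the
smallest value of $\omega\cdot\beta$ with $c_{\beta}\neq0$. The part of the
image in this degree is a finite sum of distinct exponentials
$e^{y_{2}\cdot\beta}$, whose coefficients are nonzero and do not depend on
$y_{2}$. Such a sum is not zero. $\Box$

\subsection{Quantum K-theory}

Let $K$ be the topological K-group $K^{0}(X)$ modulo torsion. Let
$\Phi_{1},\ldots,\Phi_{N}$ be a basis of $K$, and let $\Phi^{1},\ldots,\Phi^{N}$
be the dual basis for the unimodular pairing $\chi(X,\cdot\otimes\cdot)$. We
identify $K\otimes\CC$ with $H$ by the Chern character. The Adams operation
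$\Psi^{m}$ then acts on $H^{2j}$ by $m^{j}$.

Introduce variables $s_{1},\ldots,s_{N}$. We write $x=(Q,s)$ and
$x^{\alpha}=Q^{\beta}s_{1}^{k_{1}}\cdots s_{N}^{k_{N}}$ for
$\alpha=(\beta,k_{1},\ldots,k_{N})$. Define an operator $S(x,q)$ by
\[ S\Phi=\Phi+\sum_{\alpha\neq0}\sum_{i}x^{\alpha}
   \Big\langle\frac{\Phi_{i}}{1-qL},\Phi\Big\rangle_{\alpha}\Phi^{i}. \]
The bracket is an Euler characteristic on the space of genus-0 stable maps of
class $\beta$, with its virtual structure sheaf. The first two marked points
carry the displayed insertions, and $L$ is the cotangent line at the first. For
each $j$ there are $k_{j}$ further points carrying $\Phi_{j}$, and we take the
part invariant under the permutations of these points.

\begin{pro}[\cite{G}, \cite{GT}] \label{pro:Givental}
{\rm (i)} $S(0,q)=1$, and the coefficients of $S$ lie in
$\End(K)\otimes\ZZ[q,(1-q^{m})^{-1}:m\geq1]$.

{\rm (ii)} Put $q=e^{-z}$. The expansion of $S$ at $z=0$ has the form
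\[ S=\Delta\,M(\tau(x),z)\,G,\qquad G\in GL(H\otimes\CC[[z,x]]). \]
Here $\Delta$ is the cup product with an invertible element of $H((z))$,
$\tau(0)\in H^{\geq4}$, and $\tau(x)\equiv\tau(0)+\sum s_{i}\Phi_{i}$ modulo $Q$
and $(s)^{2}$.

{\rm (iii)} If $\zeta$ is a root of unity of order $m>1$, the expansion of $S$
at $q=\zeta$ has the form
\[ S(x,q)=\Delta_{\zeta}\,\Psi^{m}\,S(x^{m},q^{m^{2}})\,G_{\zeta},\qquad
   G_{\zeta}\in GL(H\otimes\CC[[q-\zeta,x]]). \]
Here $\Delta_{\zeta}$ is the cup product with a unit of $H[[q-\zeta]]$, and
$x\mapsto x^{m}$ means $x^{\alpha}\mapsto x^{m\alpha}$.
\end{pro}

We explain how to read this from the references. In \cite{G} the J-function is
a sequence $({\bf f}_{1},{\bf f}_{2},\ldots)$ depending on inputs
${\bf t}_{1},{\bf t}_{2},\ldots$, where
${\bf f}_{m}={\bf f}_{1}({\bf t}_{m},{\bf t}_{2m},\ldots)$. Take the ground ring
$\CC[[x]]$, with Adams operations $x\mapsto x^{m}$. Then $S\Phi$ is the
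derivative of ${\bf f}_{1}$ with respect to ${\bf t}_{1}$ in the direction
$\Phi$, at the point where all inputs equal $\sum s_{i}\Phi_{i}$. Its
coefficients are rational functions with poles at roots of unity. Their Taylor
coefficients at $q=0$ are Euler characteristics, hence integers. This gives (i).

By \cite[Theorem 1(i)]{G}, the expansion of ${\bf f}_{1}$ at $q=1$ lies on the
cone of fake quantum K-theory. So the columns of $S$ lie in a tangent space
$\mathcal{T}$ of this cone. By quantum Riemann-Roch (\cite{CG}, \cite{GT}),
$\mathcal{T}$ is spanned over $\CC[[z,x]]$ by the columns of $\Delta M(\tau,z)$
for some $\tau=\tau(x)$. Here $\Delta$ is $e^{w/z}$ times a unit of $H[[z]]$,
with $w\in H^{\geq4}$. Each $Q^{\beta}$ coefficient of $M$ is polynomial in the
components of $\tau$ in $H^{\geq4}$, so the substitution makes sense. Setting
$x=0$ gives $\tau(0)=-w$ and shows that $G$ is invertible. Modulo $Q$ and
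$(s)^{2}$ we have $S=1+\sum s_{i}\Phi_{i}/(1-q)$, which gives the linear term of
$\tau(x)$. This is (ii).

By \cite[Theorem 1(ii)]{G}, the expansion of ${\bf f}_{1}(\zeta q^{1/m})$ at
$q=1$ lies in the module spanned by $\Delta_{\zeta}\Psi^{m}(\mathcal{T}_{m})$.
Here $\mathcal{T}_{m}$ is the tangent space at ${\bf f}_{m}$, and $\Psi^{m}$
also acts by $x\mapsto x^{m}$ and $q\mapsto q^{m}$. The class $\Delta_{\zeta}$
is the exponential of a difference of two sums whose poles cancel. The module
does not depend on ${\bf t}_{1}$, so it contains the columns of $S$. At our
point $\mathcal{T}_{m}=\mathcal{T}$ is spanned by the columns of $S$. This gives
the formula in (iii), and setting $x=0$ shows that $G_{\zeta}$ is invertible.

\subsection{Leading terms and valuations} \label{sec:conv}

Fix an injective additive real valued function $\alpha\mapsto|\alpha|$ on the
lattice of exponents. We choose it positive on the nonzero exponents of
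$\ZZ[[x]]$, with only finitely many of them below any bound. The {\it leading
term} of a series is its nonzero term with the smallest $|\alpha|$.

Any $B\in\End(H)$ is a sum of operators $B_{j}$ which raise the degree by
$j\in\ZZ$. For $B\neq0$, let $\ord B$ be the smallest $j$ with $B_{j}\neq0$. Let
$\Pi\in\End(K)$ be the product with the class of a point. Then $\ord B\leq n$,
and equality holds only when $B$ is a multiple of $\Pi$.

The letter $p$ always denotes a prime which is large with respect to the data
already chosen. Unless stated otherwise, $\zeta$ is a primitive $p$-th root of
unity and $\pi=\zeta-1$. Let $v$ be the valuation of $\QQ(\zeta)$ with
$v(\pi)=1$, so that $v(p)=p-1$. For a series in $\ZZ_{(p)}[\zeta][[x]]$, or a
matrix in the basis $\Phi_{i}$, we take the minimum of $v$ over all
coefficients. Since $\mathbb{F}_{p}[[x]]$ is a domain, this defines a discrete
valuation on the fraction field of $\ZZ_{(p)}[\zeta][[x]]$.

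\section{Relations between $q=1$ and other roots of unity}

In this section we construct an integral model of $QH(X)$ and compare it with
difference operators at $q=\zeta$. Let
$\xi=(D,l_{1},\ldots,l_{N})\in H^{2}(X,\ZZ)\times\ZZ^{N}$, and put
$\xi(\alpha)=D\cdot\beta+\sum l_{i}k_{i}$. Define
\[ \partial_{\xi}x^{\alpha}=\xi(\alpha)x^{\alpha},\qquad
   T_{\xi}x^{\alpha}=q^{\xi(\alpha)}x^{\alpha}. \]
Let $P_{\xi}=e^{-D}\in GL(K)$ be the product with the line bundle whose first
Chern class is $-D$. We set
\[ A_{\xi}(x,q)=S^{-1}P_{\xi}\,T_{\xi}(S). \]
Let $U=G_{\zeta}|_{q=\zeta}$, and define a ring endomorphism $\Theta$ of
$\End(H)[[x]]$ by
\[ \Theta(b)=U^{-1}\,b(x^{p})\,U. \]

\begin{lem} \label{lem:A}
{\rm (i)} The coefficients of $A_{\xi}$ lie in $\End(K)[q,q^{-1}]$.

{\rm (ii)} Let $a_{\xi}=A_{\xi}(x,1)$, $G_{0}=G|_{z=0}$ and
$w_{\xi}=D+\partial_{\xi}\tau(x)$. Then
$a_{\xi}=G_{0}^{-1}\exp(-w_{\xi}\bullet)\,G_{0}$, where the product is taken at
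$\tau(x)$.

{\rm (iii)} Let $\sigma_{\xi}$ be the semilinear operator
$A_{\xi}\circ T_{\xi}$ at $q=\zeta$. Then $\sigma_{\xi}^{p}=\Theta(a_{\xi})$.
\end{lem}
{\bf Proof}: For $q=e^{-z}$ we have $P_{\xi}T_{\xi}=\exp(-D-z\partial_{\xi})$.
The operator $\Delta$ commutes with $D$ and $\partial_{\xi}$. So by
(\ref{eqn:QDE}) and Proposition~\ref{pro:Givental} (ii), for every rational $t$,
\begin{equation} \label{eqn:flow}
 S^{-1}\circ e^{-t(D+z\partial_{\xi})}\circ S
 =G^{-1}\circ e^{-t(z\partial_{\xi}+w_{\xi}\bullet)}\circ G .
\end{equation}
The operator $w_{\xi}\bullet$ is nilpotent modulo $x$. Hence the right hand side
converges and preserves $H\otimes\CC[[z,x]]$. Taking $t=1$, we see that
$A_{\xi}$ has no pole at $q=1$, and we obtain (ii).

Next let $\zeta$ have any order $m>1$. Near $\zeta$ put
$q^{m^{2}}=e^{-z'}$, so that $q^{m}=e^{-z'/m}$, and write
$S'=S(x^{m},q^{m^{2}})$. Since $(\Psi^{m})^{-1}P_{\xi}\Psi^{m}=e^{-D/m}$,
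Proposition~\ref{pro:Givental} (iii) gives
\begin{equation} \label{eqn:Azeta}
 A_{\xi}=G_{\zeta}^{-1}\,\big\{S'^{-1}e^{-D/m}\,T_{\xi}(S')\big\}\,
 T_{\xi}(G_{\zeta}).
\end{equation}
The operator $T_{\xi}$ multiplies $x^{m\alpha}$ by $e^{-z'\xi(\alpha)/m}$. So the
matrix in braces comes from (\ref{eqn:flow}) with $t=1/m$, in the variables
$x^{m}$ and $z'$. Thus $A_{\xi}$ has no pole at $\zeta$. By
Proposition~\ref{pro:Givental} (i), the entries of its coefficients are integral
Laurent polynomials divided by products of cyclotomic polynomials. These
denominators are monic, so (i) follows.

Finally take $m=p$ and replace $\xi$ by $p\xi$ in (\ref{eqn:Azeta}). The matrix
in braces becomes $A_{\xi}(x^{p},q^{p^{2}})$, and $T_{p\xi}$ is the identity at
$q=\zeta$. Therefore $A_{p\xi}(x,\zeta)=\Theta(a_{\xi})$. Since
$A_{\xi}\circ T_{\xi}=S^{-1}\circ P_{\xi}T_{\xi}\circ S$, we have
$(A_{\xi}\circ T_{\xi})^{p}=A_{p\xi}\circ T_{p\xi}$. This proves (iii). $\Box$

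From now on we only use the $N$ elements $\xi$ with
$\partial_{\xi}=s_{i}\partial/\partial s_{i}$, and we denote the corresponding
objects by $a_{i}$, $w_{i}$, $\sigma_{i}$. Let $F$ be the fraction field of
$\ZZ[[x]]$. Let $f_{i}\in\ZZ[[x]][t]$ be the square free part of the
characteristic polynomial of $a_{i}$ over $F$, with denominators cleared.

\begin{lem} \label{lem:model}
If $X$ has depth at least $k$, then some product
$f_{i_{1}}(a_{i_{1}})\cdots f_{i_{k}}(a_{i_{k}})$ is not zero.
\end{lem}
{\bf Proof}: Let $\mathcal{A}$ be the $F$-algebra generated by the $a_{i}$, and
let $F'$ be the fraction field of $\CC[[x]]$. By Lemma~\ref{lem:A} (ii),
conjugation by $G_{0}$ identifies $\mathcal{A}\otimes F'$ with the subalgebra of
$(H\otimes F',\bullet)$ generated by the quantum exponentials $\exp(-w_{i})$.
Now $(1-\exp(-w_{i}))/s_{i}\equiv\Phi_{i}$ modulo $x$. So this subalgebra is all
of $H\otimes F'$.

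By Proposition~\ref{pro:Givental} (ii), the components of $\tau(Q,s)-\tau(Q,0)$
can be used as formal variables in place of $s$. So Lemma~\ref{lem:generic}
applies, and the nilradical of $\mathcal{A}$ has nonzero $k$-th power. This
nilradical is generated by the $f_{i}(a_{i})$. Indeed these elements are
nilpotent, and the quotient by them is generated by commuting separable
elements, so it is reduced. $\Box$

\begin{lem} \label{lem:lead}
Let $B\in\End(K)\otimes\QQ$ be nonzero, and let $p$ be large. If
$B'=U(0)^{-1}BU(0)$ has entries in $\QQ(\zeta)$, then $v(B')\leq(p-1)\ord B$.
\end{lem}
{\bf Proof}: Setting $x=0$ in Proposition~\ref{pro:Givental} (iii) gives
$U(0)^{-1}=\Delta_{\zeta}(\zeta)\Psi^{p}$. Let $j=\ord B$. Conjugation by
$\Psi^{p}$ multiplies each $B_{i}$ by $p^{i}$. Conjugation by an invertible cup
product does not change the component of lowest degree. Hence
$B'_{j}=p^{j}B_{j}$. For large $p$, the projections of $H$ to its homogeneous
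parts are $p$-integral in the basis $\Phi_{i}$, and $v(B_{j})=0$. Therefore
$v(B')\leq v(B'_{j})=j(p-1)$. $\Box$

\section{A bound for the depth} \label{sec:bound}

We will show that each $\Theta(f_{i}(a_{i}))$ is divisible by $p$, up to a power
of $\pi$ which does not depend on $p$. The first step is a difference analogue
of the lattice argument of G\'erard and Levelt \cite{GL}.

\begin{lem} \label{lem:GL}
Let $\mathcal{O}$ be a discrete valuation ring which contains $\ZZ[\zeta]$ and
has uniformizer $\pi$. Let $T$ be an automorphism of $\mathcal{O}$ which fixes
$\zeta$ and is the identity modulo $\pi$. Let $\sigma$ be a $T$-semilinear
endomorphism of a free $\mathcal{O}$-module $V$ of rank $r$. If $\sigma^{p}-1$
is nilpotent, then $(\sigma^{p}-1)V\subset\pi^{p-r+1}V$.
\end{lem}
{\bf Proof}: Let $\delta=(\sigma-1)/\pi$, acting on $V[1/\pi]$. It commutes with
$\ZZ[\zeta]$. For $c\in\mathcal{O}$ it satisfies
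\begin{equation} \label{eqn:Leibniz}
 \delta(cy)=T(c)\,\delta y+\frac{T(c)-c}{\pi}\,y,
\end{equation}
where both coefficients lie in $\mathcal{O}$. We have
\[ \sigma^{p}-1=\prod_{j=0}^{p-1}(\sigma-\zeta^{j})=\pi^{p}g(\delta),\qquad
   g(t)=\prod_{j=0}^{p-1}\Big(t-\frac{\zeta^{j}-1}{\pi}\Big)\in\ZZ[\zeta][t]. \]
So a power of the monic polynomial $g$ annihilates $\delta$.

Fix $y\in V$, and let $V_{y}=\sum_{j\geq0}\mathcal{O}\,\delta^{j}y$. This module
is finitely generated, hence free of rank at most $r$. By (\ref{eqn:Leibniz}) it
is stable under $\delta$. In $V_{y}/\pi V_{y}$ consider the spans of
$y,\ldots,\delta^{j}y$. By (\ref{eqn:Leibniz}) again, once two consecutive spans
agree, all later ones agree. So $y,\ldots,\delta^{r-1}y$ span $V_{y}/\pi V_{y}$,
and by Nakayama's lemma they generate $V_{y}$. Since $\delta V\subset\pi^{-1}V$,
we get $V_{y}\subset\pi^{1-r}V$. Therefore
$(\sigma^{p}-1)y\in\pi^{p}V_{y}\subset\pi^{p-r+1}V$. $\Box$

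\begin{pro} \label{pro:small}
For all large $p$ and every $i$, the matrix $\Theta(f_{i}(a_{i}))$ has entries
in $\ZZ[\zeta][[x]]$, and
\[ v\big(\Theta(f_{i}(a_{i}))\big)\geq p-N+1. \]
\end{pro}
{\bf Proof}: We drop the index $i$. Let $\tilde f$ be obtained from $f$ by
$x\mapsto x^{p}$. By Lemma~\ref{lem:A}, $\Theta(f(a))=\tilde f(\sigma^{p})$. This
matrix has entries in $\ZZ[\zeta][[x]]$, and it is nilpotent because $f(a)$ is.

The leading coefficient, the constant term and the discriminant of $f$ are
nonzero series. For large $p$ they are nonzero modulo $p$, and the same then
holds for $\tilde f$. Complete the fraction field of $\ZZ_{(p)}[\zeta][[x]]$
with respect to $v$, and pass to a finite unramified extension in which $f$ and
$\tilde f$ split. Let $\mathcal{O}$ be its valuation ring. The roots of each of
the two polynomials are units which are distinct modulo $\pi$.

The automorphism $T:s_{i}\mapsto\zeta s_{i}$ preserves $v$ and is the identity
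on the residue field. As the extension is unramified, $T$ extends uniquely to an
automorphism of $\mathcal{O}$ which is the identity modulo $\pi$. By uniqueness
$T^{p}=1$. Since $T$ fixes the coefficients of $\tilde f$, it fixes each of its
roots.

The module $\mathcal{O}^{N}$ is the direct sum of the generalized eigenmodules
of the linear operator $\sigma^{p}$. Each of them is stable under $\sigma$. Let
$V$ be one of them, of rank $r$, with eigenvalue $\Lambda$. On $V/\pi V$ the
operator $\sigma$ is linear and agrees with $a$. Its eigenvalues there are roots
of $f$ modulo $\pi$, so they lie in the residue field. They all have $p$-th
power $\Lambda$ modulo $\pi$. In characteristic $p$ this forces them to be equal
to a single element $\bar\lambda$.

Let $d$ be the determinant of the matrix of $\sigma$ in a basis of $V$. Then $d$
reduces to $\bar\lambda^{r}$. Since $r<p$, Hensel's lemma gives a lift
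$\lambda\in\mathcal{O}$ of $\bar\lambda$ with $\lambda^{r}=d$. Put
$\Lambda'=\prod_{j=0}^{p-1}T^{j}(\lambda)$. Then
\[ \Lambda'^{\,r}=\prod_{j=0}^{p-1}T^{j}(d)=\det(\sigma^{p}|_{V})=\Lambda^{r},
   \qquad \Lambda'\equiv\lambda^{p}\equiv\Lambda \pmod{\pi}. \]
The $r$-th roots of unity are distinct modulo $\pi$, so $\Lambda'=\Lambda$.
Consequently $(\lambda^{-1}\sigma)^{p}=\Lambda^{-1}\sigma^{p}$ is unipotent on
$V$. Lemma~\ref{lem:GL}, applied to $\lambda^{-1}\sigma$, gives
$(\sigma^{p}-\Lambda)V\subset\pi^{p-N+1}V$. Since $t-\Lambda$ divides $\tilde f$
in $\mathcal{O}[t]$, the proposition follows. $\Box$

\begin{thm} \label{thm:order}
Let $b=f_{i_{1}}(a_{i_{1}})\cdots f_{i_{k}}(a_{i_{k}})$ be nonzero, with leading
term $Bx^{\alpha_{0}}$. Then $\ord B\geq k$. In particular, the depth of $X$ is
at most $n$.
\end{thm}
{\bf Proof}: By Proposition~\ref{pro:small}, for all large $p$,
\begin{equation} \label{eqn:vb}
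 v(\Theta(b))\geq k(p-N+1).
\end{equation}
The leading term of $\Theta(b)$ is $U(0)^{-1}BU(0)\,x^{p\alpha_{0}}$. So
Lemma~\ref{lem:lead} gives $(p-1)\ord B\geq k(p-N+1)$. Letting $p$ tend to
infinity, we obtain $\ord B\geq k$. The last statement follows from
Lemma~\ref{lem:model}, since $\ord B\leq n$. $\Box$

\section{A necessary condition for maximal depth} \label{sec:necessary}

In this section we assume that $X$ has depth $n$, and we prove that $X$ is not
uniruled. We do this by studying the poles of
\[ W(x,q)=S^{-1}\,\Pi\,S=\sum_{\alpha}W_{\alpha}(q)\,x^{\alpha}. \]
We have $W_{0}=\Pi$. The entries of each $W_{\alpha}$ are integral polynomials
divided by products of cyclotomic polynomials. The operator $\Pi$ commutes with
cup products, and $(\Psi^{m})^{-1}\Pi\Psi^{m}=m^{-n}\Pi$. So at a root of unity
$\zeta$ of any order $m>1$, Proposition~\ref{pro:Givental} (iii) gives
\begin{equation} \label{eqn:W}
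 W(x,q)=m^{-n}\,G_{\zeta}^{-1}\,W(x^{m},q^{m^{2}})\,G_{\zeta}.
\end{equation}

By Lemma~\ref{lem:model} and Theorem~\ref{thm:order}, there is a product $b$ of
$n$ factors $f_{i}(a_{i})$ whose leading term is $c\,\Pi\,x^{\alpha_{0}}$, with
$c\in\QQ^{*}$. Choose $\epsilon>0$ such that $|\alpha|\geq\epsilon$ for all
nonzero exponents, and $|\alpha|\geq|\alpha_{0}|+\epsilon$ for all other
exponents which occur in $b$. By (\ref{eqn:W}),
\begin{equation} \label{eqn:nopole}
 \mbox{$W_{\alpha}$ has no pole at roots of unity of order $m>1$ if
 $|\alpha|<m\epsilon$.}
\end{equation}

\begin{lem} \label{lem:bounded}
Every $W_{\alpha}$ has a pole of order at most $nN$ at $q=1$.
\end{lem}
{\bf Proof}: Fix $\alpha$, and suppose that $W_{\alpha}$ has a pole of order
$l\geq1$. Write $W_{\alpha}=R(q)/(1-q)^{l}$ with $R(1)\neq0$. For large $p$ the
matrix $R(\zeta)$ is $p$-integral, and $R(\zeta)\equiv R(1)\not\equiv0$ modulo
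$\pi$. So $v(W_{\alpha}(\zeta))=-l$.

We may also assume that $|\alpha|<p\epsilon$ and $v(c)=0$. By (\ref{eqn:W}), the
coefficient of $x^{\alpha}$ in $U^{-1}\Pi U$ is $p^{n}W_{\alpha}(\zeta)$. By the
choice of $\epsilon$, only the leading term of $b$ contributes to the
coefficient of $x^{p\alpha_{0}+\alpha}$ in $\Theta(b)$. This coefficient is
therefore $c\,p^{n}W_{\alpha}(\zeta)$. Now (\ref{eqn:vb}) gives
$n(p-1)-l\geq n(p-N+1)$, so $l\leq nN$. $\Box$

\begin{lem} \label{lem:regular}
No $W_{\alpha}$ has a pole at $q=1$.
\end{lem}
{\bf Proof}: Suppose the contrary. By Lemma~\ref{lem:bounded} there is a largest
pole order $l\geq1$. Let $Bx^{\alpha_{1}}$ be the leading term of the series
$(1-q)^{l}W|_{q=1}$. For a large prime $p$, consider the rational function
$w(q)=W_{p\alpha_{1}}(q)$. By (\ref{eqn:W}), it has poles of order at most $l$ at
the primitive $p$-th roots of unity, and
\begin{equation} \label{eqn:top}
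 (1-q^{p^{2}})^{l}\,w(q)\big|_{q=\zeta}=p^{-n}\,U(0)^{-1}BU(0).
\end{equation}
Since $\ord B\leq n$, Lemma~\ref{lem:lead} shows that this matrix has valuation
at most $0$.

On the other hand, $|p\alpha_{1}|<p^{2}\epsilon$ for large $p$. By
(\ref{eqn:nopole}), $w$ has no pole at roots of unity of order
$p^{2},p^{3},\ldots$. So $(1-q^{p})^{l}w(q)$ is an integral polynomial matrix
divided by a product of cyclotomic polynomials whose orders are not among
$1,p,p^{2},\ldots$. The value of such a cyclotomic polynomial at $1$ is prime to
$p$, so its value at $\zeta$ has valuation $0$. Thus $(1-q^{p})^{l}w(q)$ is
$p$-integral at $q=\zeta$. The polynomial $(1-q^{p^{2}})/(1-q^{p})$ takes the
value $p$ at $\zeta$. Hence the left hand side of (\ref{eqn:top}) has valuation
at least $l(p-1)>0$. This is a contradiction. $\Box$

\medskip\noindent
{\bf Proof of Theorem~\ref{thm:depth}}: A point has depth $0$, and for $n\geq1$
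the first statement is contained in Theorem~\ref{thm:order}. Suppose that $X$
has depth $n\geq1$. By Proposition~\ref{pro:Givental} (ii),
$W=G^{-1}M^{-1}\Pi MG$, where $M=M(\tau(x),z)$. By Lemma~\ref{lem:regular},
$M^{-1}\Pi M$ has no pole at $z=0$. Each of its coefficients is a polynomial in
$z^{-1}$, and $M=1+O(z^{-1})$. So $M^{-1}\Pi M=\Pi$.

Let $\omega$ be an ample class. Then $\Pi M\omega=M\Pi\omega=0$, that is,
$(M\omega,[{\rm pt}])=0$. Take the coefficient of $z^{-1}$ in (\ref{eqn:M}). The
change of variables $s\mapsto\tau(x)$ is invertible, so this coefficient
vanishes identically in $\tau$ (cf. Lemma~\ref{lem:generic}). By the divisor
axiom, $\langle[{\rm pt}],a_{1},\ldots,a_{k}\rangle_{0,k+1,\beta}=0$ for all
$\beta\neq0$ and all $a_{i}\in H$. By the theorem of Koll\'ar and Ruan, $X$ is
not uniruled. $\Box$

\section{A family of additive invariants} \label{sec:additive}

We now pass from quantum cohomology to $\mathcal{M}$. The construction is a
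version of the theory of atoms in \cite{KKPY}. For an eigenvalue $u\in F_{X}$ of
$E\bullet$, the generalized eigenspace $\mathcal{A}_{u}$ is a direct factor of
the algebra $QH(X)$. By the splitting lemma for formal connections, there is a
unique decomposition
\[ H\otimes F_{X}[[z]]=\bigoplus_{u}\mathcal{V}_{u} \]
which is stable under $z\nabla$ and reduces to $\bigoplus\mathcal{A}_{u}$ modulo
$z$. We call the triples $(\mathcal{A}_{u},\mathcal{V}_{u},\nabla)$ the
{\it blocks} of $X$.

We need the following results, which we restrict to even classes and even
parameters. The quantum D-module of $X$ is $H[[z]]$ with the operators $z\nabla$
and $z\partial/\partial\tau^{i}+\gamma_{i}\bullet$.

\begin{thm} \label{thm:Iritani}
{\rm (i) (\cite[Theorems 1.1 and 5.18]{I})} Let $\widetilde X$ be the blow-up of
$X$ along a smooth subvariety $Z$ of codimension $r\geq2$. After an extension of
the Novikov rings and an invertible formal change of variables, the quantum
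D-module of $\widetilde X$ is isomorphic to the direct sum of that of $X$ and
$r-1$ copies of that of $Z$.

{\rm (ii) (\cite{IK})} If $V$ is a vector bundle of rank $r\geq2$ on a smooth
projective variety $Z$, then in the same sense the quantum D-module of $\PP(V)$
is the direct sum of $r$ copies of that of $Z$.
\end{thm}

In both cases the new ground ring consists of power series in the Novikov
variables of the base, over a field of Laurent series in a root of the inverse
of the variable of a contracted line. Each summand has its own independent
parameters. The positivity assumption on $V$ in \cite{IK} can be met by twisting
$V$ with a line bundle.

\begin{pro} \label{pro:additive}
Let $\varphi$ be an integer valued function of blocks which is invariant under
isomorphisms and under extensions of the algebraically closed ground field. For
a smooth projective variety $X$, let $\varphi(X)$ be the sum of $\varphi$ over
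the blocks of $X$. Then $\varphi$ extends to a group homomorphism
$\mathcal{M}\to\ZZ$ such that $\varphi(\LL\, y)=\varphi(y)$ for all $y$.
\end{pro}
{\bf Proof}: In Theorem~\ref{thm:Iritani}, the Novikov monomials of
$\widetilde X$ or of $\PP(V)$ are sent to distinct monomials. The substitution
for each summand has the form considered in Lemma~\ref{lem:generic}. So all the
rings $R_{X}$, $R_{Z}$, $R_{\widetilde X}$, $R_{\PP(V)}$ which occur are embedded
in the new ground ring. Reducing the operators
$z\partial/\partial\tau^{i}+\gamma_{i}\bullet$ and $z\nabla$ modulo $z$, we obtain
an isomorphism of quantum algebras which matches the Euler vector fields.

Different summands have no common eigenvalue. Indeed, an eigenvalue of one
summand has derivative $1$ along the identity direction of that summand, and
derivative $0$ along the identity directions of the others. So, after a field
extension, the blocks of the direct sum are exactly the blocks of the summands.
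Hence
\[ \varphi(\widetilde X)=\varphi(X)+(r-1)\varphi(Z),\qquad
   \varphi(\PP(V))=r\,\varphi(Z). \]
If $D$ is the exceptional divisor of $\widetilde X$, this gives
$\varphi(\widetilde X)-\varphi(D)=\varphi(X)-\varphi(Z)$. By Bittner's theorem
\cite{Bi}, these relations present the group $K_{0}$ on the classes of smooth
projective varieties. So $\varphi$ is defined on $K_{0}$. Finally
$\varphi(\LL[X])=\varphi(X\times\PP^{1})-\varphi(X)=\varphi(X)$, and therefore
$\varphi$ extends to $\mathcal{M}$. $\Box$

\section{Some sufficient conditions for maximal depth} \label{sec:sufficient}

By Levelt's theorem \cite{Le}, the operator $\nabla$ on $\mathcal{V}_{u}[z^{-1}]$
has a Jordan decomposition. We denote its nilpotent part by $\mathcal{N}$. If
$\nabla$ is equivalent to $z\partial_{z}+R$ plus a scalar, where $R$ is a
constant nilpotent matrix, then $\mathcal{N}$ is conjugate to $R$. We call a
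block {\it regular} if $\nabla+u/z$ has a regular singularity at $z=0$. The
following degree count is well known (cf. \cite{KKPY}).

\begin{lem} \label{lem:nef}
If $K_{X}$ is nef, then $X$ has a single block, and $\dim\nil(X)^{n}=1$. This
block is regular, and $\mathcal{N}$ is conjugate to the cup product with
$-c_{1}(X)$.
\end{lem}
{\bf Proof}: By the dimension axiom, the $Q^{\beta}$ part of $a\bullet b$ has
degree at least $\deg a+\deg b-c_{1}(X)\cdot\beta$. Since
$c_{1}(X)\cdot\beta\leq0$, the classes of positive degree span a nilpotent
ideal. So $QH(X)$ is local, and $\nil(X)^{n}$ is contained in the span of the
point class. It contains the $n$-th quantum power of an ample class, which is
nonzero modulo $Q$.

By the divisor axiom, only classes with $c_{1}(X)\cdot\beta<0$ contribute to the
quantum corrections of $c_{1}(X)\bullet$. So $E\bullet$ is the sum of
$\tau^{1}$, the cup product with $c_{1}(X)$, and an operator which raises the
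degree by at least $2$. Therefore
\[ z^{\mu}\,(\nabla+\tau^{1}/z)\,z^{-\mu}=z\partial_{z}-c_{1}(X)+O(z). \]
The residue is nilpotent, so the term $O(z)$ can be removed by a formal gauge
transformation. $\Box$

\medskip\noindent
{\bf Proof of Theorem~\ref{thm:uniruled}}: Let $\varphi$ assign to a block the
dimension of the $n$-th power of the nilradical of $\mathcal{A}_{u}$. Then
$\varphi(Y)=\dim\nil(Y)^{n}$ for every smooth projective $Y$. By
Theorem~\ref{thm:depth}, $\varphi(Y)=0$ if $\dim Y<n$, and also if $Y$ is a
uniruled $n$-fold.

By resolution of singularities, the class of any variety of dimension less than
$n$ is an integral combination of classes of smooth projective varieties of
dimension less than $n$. So $\varphi$ vanishes on all such classes. It follows
that $\varphi$ is a birational invariant of arbitrary $n$-dimensional varieties,
and that it vanishes on the uniruled ones. By Proposition~\ref{pro:additive},
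$\varphi$ vanishes on the submodule in the statement. But if $X_{0}$ is a smooth
minimal model of $X$, then $\varphi(X)=\varphi(X_{0})=1$ by
Lemma~\ref{lem:nef}. The last assertion follows, since L-equivalent varieties
have the same dimension. $\Box$

\medskip\noindent
{\bf Proof of Theorem~\ref{thm:kodaira}}: We first prove (i). Let $n$ be the
common dimension. Let $\varphi_{k}$ assign to a block the rank of
$\mathcal{N}^{k}$ if the nilradical of $\mathcal{A}_{u}$ has nonzero $n$-th
power, and $0$ otherwise. By Theorem~\ref{thm:depth}, $\varphi_{k}$ vanishes in
dimension less than $n$. So it is a birational invariant of $n$-folds. By
Lemma~\ref{lem:nef}, $\varphi_{k}(X)\neq0$ if and only if $k\leq\nu(X)$, and
likewise for $Y$. Since $\varphi_{k}(X)=\varphi_{k}(Y)$, we get $\nu(X)=\nu(Y)$.

For (ii) we apply Proposition~\ref{pro:additive} to three functions: the
constant $1$, the indicator function of the regular blocks, and the rank of
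$\mathcal{N}^{k}$. Together with Lemma~\ref{lem:nef}, this shows that $Y$ has a
single block, that this block is regular, and that on it $\mathcal{N}^{k}$ has
the same rank as $c_{1}(X)^{k}$.

Let $u$ be the eigenvalue of this block. Then $\nabla+u/z$ is an algebraic
connection on $\PP^{1}\setminus\{0,\infty\}$ with regular singularities at both
missing points. Such a connection is isomorphic to $z\partial_{z}+R$ with $R$
constant. So its nilpotent parts at $0$ and at $\infty$ have the same Jordan
type. At $\infty$, the term $u/z$ is removed by the gauge transformation
$e^{u/z}$. By (\ref{eqn:hom}), $\nabla$ is equivalent there to
\[ z\partial_{z}+\mu-z^{-1}c_{1}(Y)=z^{-\mu}\,(z\partial_{z}-c_{1}(Y))\,z^{\mu}. \]
Hence $\mathcal{N}^{k}$ also has the same rank as $c_{1}(Y)^{k}$. Taking $k=1$
gives the last assertion. $\Box$

\medskip
The proof of Theorem~\ref{thm:uniruled} applies to every $X$ whose depth equals
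its dimension. Here is a second source of such varieties.

\begin{lem} \label{lem:large}
Suppose that a class $D\in H^{2}(X,\CC)$ has degree zero on every rational curve
in $X$, and that $D^{n}\neq0$. Then $X$ has depth $n$, and the conclusion of
Theorem~\ref{thm:uniruled} holds for $X$.
\end{lem}
{\bf Proof}: By the divisor axiom, $D\bullet$ is the cup product with $D$. So
$D$ is nilpotent in $QH(X)$, and its $n$-th power is not zero. $\Box$

This applies whenever $X$ has a generically finite morphism to a projective
variety without rational curves. We end with some examples.

\begin{exa}
{\rm Let $B$ be Barlow's surface \cite{Ba}, which is a simply connected minimal
surface of general type with $p_{g}=0$ and $K^{2}=1$. Let $R$ be the blow-up of
$\PP^{2}$ at eight points. For every $m\geq1$, the integral cohomology groups of
$B^{m}$ and $R^{m}$ are isomorphic as Hodge structures. By
Theorem~\ref{thm:uniruled}, these two varieties are not L-equivalent, and
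$[B^{m}]$ is not a Laurent polynomial in $\LL$. The same holds for a fake
projective plane or a fake projective fourfold \cite{PY}, compared with the
projective space of the same dimension.}
\end{exa}

\begin{exa}
{\rm Let $X$ and $Y$ be smooth subvarieties of the same codimension $r\geq2$ in
a smooth projective variety. Suppose that the two blow-ups are isomorphic. Then
$(\LL+\cdots+\LL^{r-1})([X]-[Y])=0$. Every homomorphism in
Proposition~\ref{pro:additive} therefore takes the same value on $X$ and $Y$. So
the conclusions of Theorem~\ref{thm:kodaira} hold for this pair, and $Y$ is not
uniruled if $X$ has a smooth minimal model.}
\end{exa}

\begin{exa}
{\rm Both bounds in Theorem~\ref{thm:depth} are sharp. The first is attained
when $K_{X}$ is nef, by Lemma~\ref{lem:nef}. If $Z$ has dimension $n-1$ and
$K_{Z}$ is nef, then $Z\times\PP^{1}$ is uniruled, and it has depth $n-1$ by
Theorem~\ref{thm:Iritani} (ii).}
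\end{exa}

\begin{thebibliography}{KKPY}

\bibitem[BL]{BL} S. Bai and J. H. Lee, {\it Quantum Adams operations in quasimap
K-theory}, preprint, 2025.

\bibitem[Ba]{Ba} R. Barlow, {\it A simply connected surface of general type with
$p_{g}=0$}, Invent. Math. 79 (1985).

\bibitem[Bi]{Bi} F. Bittner, {\it The universal Euler characteristic for
varieties of characteristic zero}, Compos. Math. 140 (2004).

\bibitem[Bo]{Bo} L. Borisov, {\it The class of the affine line is a zero divisor
in the Grothendieck ring}, J. Algebraic Geom. 27 (2018).

\bibitem[Ch]{Ch} Z. Chen, {\it On the exponential type conjecture},
arXiv:2409.03922.

\bibitem[CG]{CG} T. Coates and A. Givental, {\it Quantum Riemann-Roch, Lefschetz
and Serre}, Ann. of Math. 165 (2007).

\bibitem[E]{E} A. Efimov, {\it Some remarks on L-equivalence of algebraic
varieties}, Selecta Math. 24 (2018).

\bibitem[GL]{GL} R. G\'erard and A. H. M. Levelt, {\it Invariants mesurant
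l'irr\'egularit\'e en un point singulier des syst\`emes d'\'equations
diff\'erentielles lin\'eaires}, Ann. Inst. Fourier 23 (1973).

\bibitem[G]{G} A. Givental, {\it Permutation-equivariant quantum K-theory X.
Quantum Hirzebruch-Riemann-Roch in genus 0}, SIGMA 16 (2020), 031;
arXiv:1710.02376.

\bibitem[GT]{GT} A. Givental and V. Tonita, {\it The Hirzebruch-Riemann-Roch
theorem in true genus-0 quantum K-theory}, in Symplectic, Poisson, and
Noncommutative Geometry, MSRI Publ. 62, 2014, 43--91.

\bibitem[I]{I} H. Iritani, {\it Quantum cohomology of blowups},
arXiv:2307.13555.

\bibitem[IK]{IK} H. Iritani and Y. Koto, {\it Quantum cohomology of projective
bundles}, arXiv:2307.03696.

\bibitem[Ka]{Ka} N. Katz, {\it Nilpotent connections and the monodromy theorem:
applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970).

\bibitem[KKPY]{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev and T. Y. Yu,
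{\it Birational invariants from Hodge structures and quantum multiplication},
arXiv:2508.05105.

\bibitem[Ko]{Ko} J. Koll\'ar, {\it Low degree polynomial equations: arithmetic,
geometry and topology}, in European Congress of Mathematics (Budapest, 1996),
Vol. I, Progr. Math. 168, 1998.

\bibitem[KoS]{KoS} P. Koroteev and A. Smirnov, {\it Quantum K-theory of quiver
varieties at roots of unity}, preprint, 2024.

\bibitem[KS]{KS} A. Kuznetsov and E. Shinder, {\it Grothendieck ring of
varieties, D- and L-equivalence, and families of quadrics}, Selecta Math. 24
(2018).

\bibitem[LL]{LL} M. Larsen and V. Lunts, {\it Motivic measures and stable
birational geometry}, Mosc. Math. J. 3 (2003).

\bibitem[Le]{Le} A. H. M. Levelt, {\it Jordan decomposition for a class of
singular differential operators}, Ark. Mat. 13 (1975).

\bibitem[LS]{LS} Q. Liu and J. Sebag, {\it The Grothendieck ring of varieties
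and piecewise isomorphisms}, Math. Z. 265 (2010).

\bibitem[PS]{PS} D. Pomerleano and P. Seidel, {\it The quantum connection,
Fourier-Laplace transform, and families of $A_{\infty}$-categories},
arXiv:2308.13567.

\bibitem[PY]{PY} G. Prasad and S.-K. Yeung, {\it Arithmetic fake projective
spaces and arithmetic fake Grassmannians}, Amer. J. Math. 131 (2009).

\bibitem[R]{R} Y. Ruan, {\it Virtual neighborhoods and pseudo-holomorphic
curves}, Turkish J. Math. 23 (1999).

\end{thebibliography}

\end{document}
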